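\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\KM}{\mathrm{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CY}{\mathcal{Y}}
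\newcommand{\La}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\cores}{cor}

\begin{document}
\title{\textbf{The Kato--Kuzumaki conjecture for function fields over $p$-adic fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated field of transcendence degree $m$ over a $p$-adic field has the property $C_i^q$ of Kato and Kuzumaki if and only if $i+q\ge m+2$. The $p$-primary part is included. The proof combines a local-global principle for norm groups on Berkovich curves with a theorem of Chevalley--Warning type over Witt vectors.
\end{abstract}

\section*{Introduction}

In the last decade there has been renewed interest in the diophantine description of cohomological dimension proposed by Kato and Kuzumaki \cite{KK}. For a variety $Z$ over a field $K$, let $N_q(Z/K)$ be the subgroup of the Milnor group $\KM_q(K)$ generated by the norms from the residue fields of the closed points of $Z$. The field $K$ is $C_i^q$ if $N_q(Z/L)=\KM_q(L)$ for every finite extension $L/K$ and every hypersurface $Z\subset\PP^n_L$ of degree $d$ with $d^i\le n$. The conjecture predicts that a perfect field is $C_i^q$ exactly when its cohomological dimension is at most $i+q$. It fails for some fields built by transfinite constructions \cite{Mer,CTM}, and the problem is to decide it for the fields of arithmetic and geometry.

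Wittenberg \cite{Wit} proved that $p$-adic fields and totally imaginary number fields are $C_1^1$. Izquierdo \cite{Izq} proved the conjecture for function fields of complex varieties, and Gambardella and Kartas \cite{GK} extended this to iterated Laurent series over such fields. For the function field of a $p$-adic curve, Izquierdo and Lucchini Arteche \cite{ILA} obtained $C_2^2$ from Poitou--Tate duality. They also proved $N_2(Z/K)=\KM_2(K)$ for $d\le n$ when the curve has a point over an unramified extension. Gambardella \cite{Gam} has related results for curves over higher local fields.

Our main result settles the conjecture for function fields of $p$-adic varieties of every dimension.

\begin{thm*}
Let $K$ be a finitely generated field of transcendence degree $m\ge0$ over a finite extension of $\Q_p$. Then $K$ is $C_i^q$ if and only if $i+q\ge m+2$.
\end{thm*}

The case $i=0$ is a known consequence of the norm residue theorem. The essential cases are $C_2^m$ and $C_1^{m+1}$. We treat one prime $\ell$ at a time, and we dispose of the entries of a symbol one after another. This requires a class of fields which is preserved in the process, and constructing it is the main part of the work. Call a perfect field $\ell$-special if its absolute Galois group is pro-$\ell$.

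\begin{thm*}
For every prime $\ell$ there is a class $\CC$ of $\ell$-special fields with the following properties.
\begin{enumerate}
\item Every countable henselian subfield of a $p$-adic field has an algebraic extension of degree prime to $\ell$ in $\CC$.
\item Let $\La\in\CC$, and let $V$ be a variety over $\La(t)$ with a point in every algebraic extension of $\La(t)$ that lies in $\CC$. Then $t\in N_1(V/\La(t))\cdot\La(t)^{\times\ell}$.
\item Every field in $\CC$ is $C_2$ and $C_1^1$.
\end{enumerate}
\end{thm*}

Somewhat stronger statements are proved in Theorem \ref{thm:normic} and Propositions \ref{prop:C2} and \ref{prop:C11}. There are two main ingredients.

\begin{itemize}
\item For (2), we consider a non-zero character of $\La(t)^\times/\ell$ which kills the norm group. We construct a cover of the line on which the character survives, and on which $V$ has a zero-cycle of degree prime to $\ell$ at every Berkovich point. A gluing argument shows that there is no such cover. The gluing is in the spirit of the patching methods of Harbater, Hartmann and Krashen \cite{HHK} and of Mehmeti \cite{Meh}.
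\item For (3), we solve congruences modulo $p^c$ over Witt vectors with a number of variables which is linear in $c$. Lang's iteration of forms \cite{Lang} then gives the bound $d^2$. When $\ell=p$, a theorem of Gabber and Ramero on valuation rings \cite{GR} replaces resolution of singularities.
\end{itemize}

Several other ideas are borrowed. The d\'evissage by Euler characteristics comes from \cite{ELW,Wit}, and the passage to the subfield generated by the entries of a symbol comes from \cite{Izq}. Towers of radicals and the model theory of tame fields were applied to the conjecture in \cite{GK}, whose transfer theorem we use. Proposition \ref{prop:PAC} is an analogue of the norm principle of Kato and Saito \cite{KS} over global fields.

\section*{Notations and conventions}

\textbf{Fields}. We fix primes $p$ and $\ell$, which may be equal. All fields have characteristic $0$ or $p$. A perfect field is $\ell$-special if and only if every polynomial of degree prime to $\ell$ has a root in it. This property passes to algebraic extensions and to relatively algebraically closed subfields. The \emph{$\ell$-closure} of $L$ is the fixed field in $\ol L$ of an $\ell$-Sylow subgroup of $\mathrm{Aut}(\ol L/L)$. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables has a non-trivial zero. By Lang and Nagata \cite{Lang,Nag}, an extension of transcendence degree $j\ge0$ of a $C_i$ field is $C_{i+j}$. A field is PAC if every geometrically integral variety over it has a rational point. Algebraic extensions of PAC fields are PAC.

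\textbf{Valued fields}. The valuation ring, value group and residue field of $L$ are $\CO_L$, $\Gamma_L$ and $\kappa_L$. A \emph{real} valuation is a non-trivial valuation with values in $\mathbb R$, and $\wh L$ is then the completion. A henselian field is tame in the sense of \cite{Kuh} if its residue characteristic is $0$, or if it is $\ell$-special with residue characteristic different from $\ell$. For a tame field $L'$ and a subfield $L$ we use the following facts \cite[Theorem 1.4 and Lemma 3.7]{Kuh}.
\begin{itemize}
\item[(K1)] If $L$ is tame and $\Gamma_L,\kappa_L$ are existentially closed in $\Gamma_{L'},\kappa_{L'}$, then $L$ is existentially closed in $L'$.
\item[(K2)] If $L$ is algebraically closed in $L'$, $\kappa_{L'}/\kappa_L$ is algebraic and $\Gamma_{L'}/\Gamma_L$ is torsion, then $L'$ is an elementary extension of $L$.
\end{itemize}
Ultraproducts are taken along a non-principal ultrafilter on $\mathbb N$, so they are countably saturated. A star denotes an ultrapower.

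\textbf{Analytic curves}. We use the structure theory of the Berkovich space of a smooth projective curve \cite{Ber90,Ber93,Duc}. It is compact, of cohomological dimension at most $1$. Every point has arbitrarily small closed neighbourhoods whose boundary is a finite set of points of type $2$. A \emph{branch} at a point of type $2$ is the rank two valuation given by a place of its residue curve. Under a finite morphism, the inverse image of a segment with ends of type $2$ is a finite graph, and after subdivision at points of type $2$ each edge maps homeomorphically onto an edge. For a Galois cover, the decomposition group is then constant on each open edge, and equals that of the two branches at its ends.

\section{Preliminaries on forms over valued fields}

\subsection{Euler characteristics}

The first lemma is standard; for (2) compare \cite{MB}.

\begin{lem}\label{lem:ultra}
Let $M$ be a field of characteristic $0$, henselian for a real valuation $v$.
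\begin{enumerate}
\item $M$ is existentially closed in $\wh M$.
\item If $f$ is an anisotropic form of degree $d$ over $M$, there is $C\ge0$ such that $v(f(x))\le d\,v(x)+C$ for all $x\neq0$, where $v(x)=\min_i v(x_i)$. In particular $M$ is $C_2$ if and only if $\wh M$ is.
\item If $M$ is $C_2$, so is every henselian field with divisible value group and residue field $M$.
\end{enumerate}
\end{lem}
\begin{proof}
The elements of $M^*$ whose valuation is bounded below by a real number form a henselian valuation ring. Its value group is non-trivial and divisible, and its residue field $M^\circ$ contains $\wh M$. As $M^\circ$ has characteristic $0$, it lifts to a subfield of $M^*$ containing $M$. Hence $M$ is existentially closed in $M^\circ$, which gives (1).

If the bound in (2) failed, $f$ would be isotropic over $M^\circ$, hence over $M$. Applied to $\wh M$, the bound shows that anisotropy is an open condition on the coefficients. Together with (1) this gives the last assertion of (2).

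Let $L$ be as in (3), with non-trivial valuation. Choose a henselian extension $L'$ with the same value group and residue field $M^\circ$. By the Ax--Kochen--Ershov theorem $L'$ is elementarily equivalent to $M^*$, so it is $C_2$. By (K1), $L$ is existentially closed in $L'$.
\end{proof}

\begin{df}
An \emph{Euler field} is an $\ell$-special field such that, for every proper scheme $X$ over a finite extension of it, the index of $X$ divides the Euler characteristic of every coherent sheaf on $X$.
\end{df}

This condition is the strong $C_1^0$ property of \cite{Wit}. Over an $\ell$-special field, a scheme of index prime to $\ell$ has a rational point. A hypersurface of degree $d\le n$ in $\PP^n$ has $\chi(\CO)=1$, so Euler fields are $C_1$.

\begin{lem}\label{lem:euler}
An $\ell$-special field $F$ is an Euler field in each of the following cases:
\begin{enumerate}
\item $F$ is PAC;
\item $\ell=p$ and $F$ has characteristic $p$;
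\item $F$ is tame, $\Gamma_F$ is divisible and $\kappa_F$ is an Euler field;
\item $\ell=p$, and $F$ has characteristic $0$ and a henselian real valuation whose completion is perfectoid.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (2), by induction on the dimension of the support, it suffices to treat $\CO_Y$ for $Y$ integral and normal. In case (1), $Y$ is geometrically integral over $F'=H^0(Y,\CO_Y)$, so it has an $F'$-point, and $[F':F]$ divides $\chi(\CO_Y)$. In case (2), assume $n=\dim Y>0$. The direct image of $\CO_Y$ under Frobenius has generic rank $p^n$ and the same Euler characteristic as $\CO_Y$. So the index divides $(p^n-1)\chi(\CO_Y)$, and it is a power of $p$.

Assertion (3) is the transfer theorem for the strong $C_1^0$ property in \cite{GK}. In case (4), Jahnke and Kartas \cite{JK} show that the ultrapower of $\wh F$ has a tame valuation with divisible value group whose residue field is an elementary extension of the tilt. This ultrapower is an Euler field by (2) and (3). Finite extensions of $F$ are existentially closed in the corresponding extensions of the ultrapower, by Lemma \ref{lem:ultra}(1). Hence $F$ is an Euler field.
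\end{proof}

Let $F$ be an Euler field and let $Y$ be an integral projective $F$-scheme with a morphism to $\PP^{N-1}_F$. Write $\CL$ for the pull-back of $\CO(1)$. The element $h=1-[\CL^{-1}]$ acts nilpotently on the Grothendieck group $G_0$ of coherent sheaves. We say that $Y$ has \emph{level $\ge s$} if, for every projective birational morphism $Y'\to Y$, there is $\xi\in G_0(Y')$ with $\chi(h^s\xi)$ prime to $\ell$. Thus $\PP^{N-1}_F$ has level $\ge N-1$, and a scheme of level $\ge0$ has an $F$-point.

\begin{lem}\label{lem:cut}
Let $Y$ have level $\ge s$, let $U\subset Y$ be an open subset containing $Y(F)$, and let $b\in H^0(U,\CL^{e})$. Suppose that the $\ell$-part $a$ of $e$ is at most $s$. Then there is an integral closed subscheme $Y_1\subset Y$ of level $\ge s-a$ which meets $U$ and on which $b$ vanishes.
\end{lem}
\begin{proof}
Put $T=(Y\setminus U)\cup\{b=0\}$. Since $\CL^e$ is trivial outside $T$, the localization sequence shows that $(1-[\CL^{-e}])G_0(Y)$ lies in the image of $G_0(T)$. Modulo $\ell$, the operator $1-[\CL^{-e}]=1-(1-h)^e$ is $h^a$ times an invertible polynomial in $h$. Therefore $\eta\mapsto\chi(h^{s-a}\eta)\bmod\ell$ is non-zero on $G_0(T)$.

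Choose an integral $Y_1\subset T$ of minimal dimension such that this map is non-zero on $[\CO_{Y_1}]$. For $Y'\to Y_1$ projective birational, the direct image of $[\CO_{Y'}]$ differs from $[\CO_{Y_1}]$ by classes of smaller dimension. So $Y_1$ has level $\ge s-a$. It has an $F$-point, so it meets $U$.
\end{proof}

\subsection{Congruences over Witt vectors}

\begin{prop}\label{prop:witt}
Let $R$ be a henselian valuation ring of characteristic $p$ whose fraction field $F$ is an Euler field. Let $f$ be a form of degree $d$ in $N>dc$ variables over $W(R)$. Then $f(x)\equiv0\pmod{p^c}$ for some $x\in W(R)^N$ with a unit coordinate.
\end{prop}
\begin{proof}
Suppose first that $\ell\neq p$. The $j$-th Witt component of $f([x_1],\dots,[x_N])$ is a form of degree $dp^j$ in the $x_i$. Applying Lemma \ref{lem:cut} $c$ times, we find a common zero in $\PP^{N-1}(F)=\PP^{N-1}(R)$ of the components with $j<c$. This proves the assertion.

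From now on $\ell=p$. Put $A=W(R)/p^c$.

\smallskip
\emph{Reduction.} We may assume that $R$ is countable and that its residue field $\kappa$ is not algebraically closed. Indeed, let $F_0\subset F$ be a countable perfect subfield containing the Witt components of the coefficients of $f$. Since $\kappa$ is infinite, there is $y\in R^*$ whose residue is transcendental over $\kappa_{F_0}$. The $p$-closure of the henselization of $F_0(y)$ embeds in $F^*$ as a valued field. It is an Euler field by Lemma \ref{lem:euler}(2), and $T^p-T-y$ has no root in its residue field. A solution over its valuation ring gives one over $R^*$, hence one over $R$.

\smallskip
\emph{The rings $H(Y)$.} Let $Y$ have level $\ge0$. Consider the pairs $(\CY,U)$ of the following kind. The scheme $\CY$ is integral, projective and flat over $R$, it is equipped with a morphism to $\PP^{N-1}_R$, and its generic fibre maps birationally to $Y$ over $\PP^{N-1}_F$. The set $U\subset\CY$ is an affine open subset containing $\CY(\kappa)$. Note that $\CY(\kappa)$ is not empty and that $U$ contains $\CY(F)$.

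Every quasi-compact open subset containing $\CY(\kappa)$ contains such a $U$. Indeed, its complement is the zero set of sections $g_1,\dots,g_r$ of an ample line bundle. As $\kappa$ is not algebraically closed, there is a form $\nu$ in $r$ variables over $R$ with anisotropic reduction. Take $U=\{\nu(g_1,\dots,g_r)\ne0\}$.

Hence the pairs form a filtered system. Let $H=H(Y)\subset F(Y)$ be the union of the rings $\CO(U)$. For $Y=\Spec F$ we get $H=R$. Every element of $F(Y)$ defines a morphism to $\PP^1_R$ on some $\CY$, so the local rings of $H$ are valuation rings.

By \cite[Theorem 6.5.8(ii) and Corollary 6.5.21]{GR}, the cotangent complex over $\F_p$ of a valuation ring of characteristic $p$ is a flat module in degree $0$. Since $R$ is perfect, $\LL_{R/\F_p}=0$. Thus $\LL_{H/R}=\Omega_{H/R}$ is a countable flat $H$-module. By Lazard's theorem it is the colimit of a sequence of finite free modules $P_n$. In particular it has projective dimension at most $1$.

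\smallskip
\emph{Liftings.} Deformation theory \cite[III.2.1.3 and III.2.2]{Ill} now gives two statements.
\begin{itemize}
\item[(a)] $H$ lifts to a flat $A$-algebra $\wt H$.
\item[(b)] If $D$ is an ultraproduct of $A$-algebras, every $R$-homomorphism $H\to D/p$ lifts to an $A$-homomorphism $\wt H\to D$.
\end{itemize}
For (a), the obstructions lie in $\Ext^2_H(\Omega_{H/R},H)=0$. For (b), they lie in the groups
\[\Ext^1_H(\Omega_{H/R},J)={\varprojlim}^1\Hom(P_n,J),\qquad J=p^jD/p^{j+1}D.\]
An element of this $\varprojlim^1$ vanishes when a certain countable system of linear equations has a solution in $J$. Every finite subsystem has a solution, and $D$ is countably saturated. So these groups are zero.

\smallskip
\emph{Induction.} We prove the following for $0\le j\le c$.
\begin{itemize}
\item[$(*)_j$] There are $Y$ of level $\ge N-1-dj$, a flat lifting $\wt H$ of $H(Y)$, and a point $x\in\PP^{N-1}(\wt H)$ lifting the given $H(Y)$-point, such that $f(x)\equiv0\pmod{p^j}$.
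\end{itemize}
For $j=0$, take $Y=\PP^{N-1}_F$ and use the smoothness of projective space.

Assume $(*)_j$ with $j<c$. Write $f(x)=p^j\wt b$, with $\wt b$ a section of $x^*\CO(d)$. The point $x$, the section $\wt b$ and this equality descend along some map $B\to\wt H$, where $B$ is a finitely presented $A$-algebra. Choose pairs $(\CY_i,U_i)$ such that the rings $\CO(U_i)$ increase, exhaust $H(Y)$, and contain the image of $B$. Then $\wt b$ gives a section $b$ of $\CL^d$ on each $U_i$.

By Lemma \ref{lem:cut}, the generic fibre of $\CY_i$ contains an integral closed subscheme $Y_i$ of level $\ge N-1-d(j+1)$ on which $b$ vanishes. Restriction to the closure of $Y_i$ gives a homomorphism $\CO(U_i)\to H(Y_i)$ which kills $b$. Choose flat liftings $\wt H_i$ of $H(Y_i)$ by (a), and let $D$ be their ultraproduct. We obtain a homomorphism $H(Y)\to D/p$, which lifts to $\wt H\to D$ by (b). Since $B$ is finitely presented, the map $B\to\CO(U_i)\to H(Y_i)$ lifts to $B\to\wt H_i$ for some $i$. Over $\wt H_i$ the section $\wt b$ becomes divisible by $p$. This proves $(*)_{j+1}$.

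Finally, start from $(*)_c$ and repeat this argument, taking for $Y_i$ an $F$-point of $\CY_i$. Then $\wt H_i=A$, and we obtain a zero of $f$ in $\PP^{N-1}(A)$. As $A$ is local, this is the required vector.
\end{proof}

\begin{thm}\label{thm:wittC2}
Let $R$ be as in Proposition \ref{prop:witt}. Let $M$ be a field of characteristic $0$, complete for a real valuation with $v(p)=1$. If there is a homomorphism $W(R)\to\CO_M$ whose image generates a dense subfield, then $M$ is $C_2$.
\end{thm}
\begin{proof}
Let $f$ be an anisotropic form of degree $d$ in $N$ variables. By Lemma \ref{lem:ultra}(2), after perturbing and scaling, we may assume that $f$ comes from $W(R)$ and satisfies $v(f(x))\le d\,v(x)+C$ with $C\in\mathbb N$. Put $f_1=f$ and $f_{j+1}=f(f_j,\dots,f_j)$, with disjoint sets of variables. Then $f_j$ has degree $d^j$ and $N^j$ variables, and by induction
\[v(f_j(x))\le d^jv(x)+Cjd^{j}.\]
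Proposition \ref{prop:witt} with $c=Cjd^j+1$ forces $N^j\le d^j(Cjd^j+1)$ for all $j$. Hence $N\le d^2$.
\end{proof}

\section{Norm groups}

In this section all fields have characteristic different from $\ell$.

\subsection{Splitting classes}

\begin{df}
A \emph{splitting class} over $K$ is a class $\CS$ of algebraic extensions of $K$, called \emph{good}, such that:
\begin{enumerate}
\item an algebraic extension into which a good one embeds is good;
\item every good extension contains a good finite extension;
\item an extension whose $\ell$-closure is good is itself good.
\end{enumerate}
We write $N_q(\CS)\subset\KM_q(K)/\ell$ for the subgroup generated by the norms from good finite extensions.
\end{df}

The basic example consists of the fields over which a given variety has a zero-cycle of degree prime to $\ell$. By (3), separable extensions suffice to generate $N_q(\CS)$. For $L/K$ algebraic, let $\CS_L$ be the class of good extensions of $L$. We need two more constructions.

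\begin{itemize}
\item For a subfield $F\subset K$, let $\CS^F$ consist of the algebraic extensions $L/F$ such that all residue fields of $K\otimes_FL$ are good. It is a splitting class over $F$. Condition (2) holds because $\Spec(K\otimes_FL)$ is the inverse limit of the finite sets attached to the finite subextensions of $L$. By the base change formula for norms, $N_q(\CS^F)$ maps into $N_q(\CS)$.
\item For $u\in K^\times$, let $\CS[u]$ consist of the algebraic extensions $L/K$ such that $u\in N_1(\CS_L)$. It is a splitting class, since such a relation is defined over a finite subextension and descends along extensions of degree prime to $\ell$. By the projection formula, $\{\beta,u\}\in N_q(\CS)$ for all $\beta\in N_{q-1}(\CS[u])$.
\end{itemize}

Let $\CD$ be a class of $\ell$-special fields which is stable under algebraic extensions. We say that $\CS$ \emph{contains} $\CD$ if every algebraic extension of $K$ lying in $\CD$ is good. If so, and if $K/F$ is algebraic, then $\CS^F$ contains $\CD$.

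\begin{df}
A field $\La$ is \emph{$\CD$-normic} if $t\in N_1(\CS)$ for every splitting class $\CS$ over $\La(t)$ containing $\CD$.
\end{df}

\begin{lem}\label{lem:formal}
Let $\CS$ be a splitting class over $K$ containing $\CD$.
\begin{enumerate}
\item If $K$ has transcendence degree $1$ over a $\CD$-normic field, then $N_1(\CS)=K^\times/\ell$.
\item Suppose that all fields in $\CD$ are $\CD$-normic. Let $t_1,\dots,t_q$ be a transcendence basis of $K$ over a subfield $k_0$ whose $\ell$-closure lies in $\CD$. Then $\{t_1,\dots,t_q\}\in N_q(\CS)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\La$ be the subfield. The elements $u$ transcendental over $\La$ generate $K^\times$, and $u\in N_1(\CS^{\La(u)})$.

(2) We may assume $K=k_0(t_1,\dots,t_q)$. For $q=0$ the field $K$ is good. For $q>0$, put $F=k_0(t_1,\dots,t_{q-1})$. The class $\CS[t_q]^F$ consists of those $L$ with $t_q\in N_1(\CS_{L(t_q)})$, so it contains $\CD$. By induction, $\{t_1,\dots,t_{q-1}\}$ lies in $N_{q-1}(\CS[t_q]^F)$, hence in $N_{q-1}(\CS[t_q])$.
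\end{proof}

For $u\in M^\times$, a \emph{root tower} of $u$ over $M$ is a field $M(u_1,u_2,\dots)$ with $u_0=-u$ and $u_{n+1}^\ell=u_n$. Put
\[M[u;n]=M[T]/(T^{\ell^n}+u)\qquad(n\ge1).\]
The norm of $T$ equals $u$ in $M^\times/\ell$. If all root towers of $u$ are good, then all factors of $M[u;n]$ are good for large $n$, by K\"onig's lemma. In that case $u\in N_1(\CS_M)$.

Now let $M$ be henselian, with $\ell$-divisible value group and residue characteristic different from $\ell$. For $\lambda/\kappa_M$ algebraic, let $M_\lambda$ be the unramified extension whose residue field is the separable closure of $\kappa_M$ in $\lambda$. If $\lambda$ is $\ell$-special, the $\ell$-closure of $M_\lambda$ has residue field $\lambda$ and divisible value group. A splitting class $\CS$ over $M$ gives the \emph{residual} splitting class $\ol\CS=\{\lambda: M_\lambda\text{ is good}\}$ over $\kappa_M$. The isomorphism $M^\times/\ell\simeq\kappa_M^\times/\ell$ is compatible with norms from unramified extensions. Hence
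\begin{equation}\label{eq:res}
N_1(\ol\CS)=\kappa_M^\times/\ell\quad\Longrightarrow\quad N_1(\CS)=M^\times/\ell .
\end{equation}

\subsection{A local-global principle}\label{sec:LG}

Let $\La$ be a countable $\ell$-special field, henselian for a real valuation. The residue characteristic may be $\ell$. Put $K=\La(t)$ and fix a non-empty splitting class $\CS$ over $K$. Let $\varphi:K^\times/\ell\to\Z/\ell$ be a character which kills $N_1(\CS)$. We look for conditions that force $\varphi=0$.

A \emph{cover} is a finite separable extension $L/K$. We put $\varphi_L=\varphi\circ N_{L/K}$. Let $X_L$ be the analytification over $\wh\La$ of the smooth projective $\La$-curve with function field $L$. Its points are the closed points of that $\La$-curve, which we call \emph{algebraic}, and the real valuations of $L$ extending that of $\La$. Let $L_x$ be the henselization of $L$ at $x$; for an algebraic point we use the order of vanishing. We call $x$ \emph{good} if $L_x$ is good.

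If $x$ is good, then $L_x$ contains a good cover $L'\supset L$. By \cite[Theorem 3.4.1]{Ber93}, the map $X_{L'}\to X_L$ is a local isomorphism at the corresponding point over $x$. In particular the good points form an open set.

Let $\CM$ be the sheaf of meromorphic functions on $X_L$, and let $\CG_L\subset\CM^\times/\CM^{\times\ell}$ be the subsheaf generated by $L^\times$.

\begin{lem}\label{lem:soft}
The map $L^\times\to H^0(X_L,\CG_L)$ is surjective, and the sheaf $\CG_L$ is soft.
\end{lem}
\begin{proof}
The sheaf of divisors is a direct sum of skyscraper sheaves, and every line bundle comes from a divisor by GAGA. Hence $H^1(X_L,\CM^\times)=0$. The same holds for the quotient sheaf $\CM^{\times\ell}$, because $X_L$ has cohomological dimension at most $1$. So a section of $\CG_L$ is the class of a rational function $g$ defined over $\wh\La$.

The section is given locally by finitely many elements of $L^\times$. Let $U$ be an open $\La$-curve on which they are units. The divisor of $g$ on $U_{\wh\La}$ is divisible by $\ell$, so $g$ defines a class in $H^1(U_{\wh\La},\mu_\ell)$. This group equals $H^1(U,\mu_\ell)$, since $\La$ and $\wh\La$ have the same absolute Galois group. Thus $g$ lies in $L^\times$ up to an $\ell$-th power.

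A section $s$ over a closed set extends to a closed neighbourhood $V$ with finite boundary. By weak approximation, some $u\in L^\times$ has the same germs as $s$ at the boundary points. Extend $s$ by $u$ outside $V$.
\end{proof}

\begin{prop}\label{prop:LG}
If all points of $X_L$ are good, then $\varphi_L=0$.
\end{prop}
\begin{proof}
Choose a finite open covering $(U_i)$ of $X_L$ and good covers $L_i\supset L$ such that an open subset $V_i\subset X_{L_i}$ maps isomorphically onto $U_i$. Let $u\in L^\times$. By softness, its class is a product of sections $s_i$ of $\CG_L$ with support in $U_i$. Transport $s_i$ to $V_i$ and extend it by $1$. By Lemma \ref{lem:soft}, the result is the class of some $g_i\in L_i^\times$.

The element $w=u/\prod_iN_{L_i/L}(g_i)$ is everywhere locally an $\ell$-th power, and so is $N_{L/K}(w)\in\La(t)$. The latter is then a constant times an $\ell$-th power. Expanding at $t=0$ shows that the constant is an $\ell$-th power. Hence $\varphi_L(u)=\sum_i\varphi_{L_i}(g_i)=0$.
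\end{proof}

\begin{df}
A subset $A\subset X_K$ is \emph{removable} if every cover $L$ with $\varphi_L\ne0$ is contained in a cover $L'$ such that $\varphi_{L'}\neq0$ and all points of $X_{L'}$ over $A$ are good.
\end{df}

\begin{cor}\label{cor:remove}
If $X_K$ is a countable union of removable sets $A_j$, then $\varphi=0$.
\end{cor}
\begin{proof}
Otherwise we construct covers $L_1\subset L_2\subset\cdots$ with $\varphi_{L_j}\ne0$ such that all points of $X_{L_j}$ over $A_j$ are good. Let $B_j\subset X_K$ be the image of the set of points of $X_{L_j}$ which are not good. These compact sets decrease, and they are non-empty by Proposition \ref{prop:LG}. Their intersection is non-empty but meets no $A_j$, which is absurd.
\end{proof}

The set of good points is removable. We now give two further sources of removable sets. Call $x\in X_K$ a \emph{norm point} if $N_1(\CS_M)=M^\times/\ell$ for every finite separable extension $M/K_x$.

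\begin{lem}\label{lem:point}
If $x$ is a norm point, then $\{x\}$ is removable.
\end{lem}
\begin{proof}
Let $\varphi_L(u)\neq0$. For each of the finitely many points $y\in X_L$ over $x$, write $uh_y^\ell=N_{E_y/L_y}(g_y)$, where $E_y$ is a non-zero \'etale $L_y$-algebra with good factors. By adding copies of $E_y$ on which $g_y=1$, we may assume that all $E_y$ have the same degree $n$. By multiplying $g_y$ by a general $\ell$-th power, we may assume that it generates $E_y$.

Choose $h\in L^\times$ close to every $h_y$. Then choose a monic $P\in L[T]$ of degree $n$, with constant term $(-1)^nuh^\ell$, close to the characteristic polynomial of every $g_y$. By Krasner's lemma, $E=L[T]/(P)$ satisfies $E\otimes_LL_y\simeq E_y$. The norm of $T$ is $uh^\ell$, so some factor $L'$ of $E$ has $\varphi_{L'}\ne0$.
\end{proof}

\begin{prop}\label{prop:criterion}
We have $N_1(\CS)=K^\times/\ell$ under the following assumptions.
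\begin{enumerate}
\item The algebraic points and the points of type $2$ of $X_K$ are norm points.
\item The non-algebraic points of type $1$ and the points of type $4$ are good.
\item Let $L$ be a cover, let $w$ be a point of type $3$ or a branch of $X_L$, and let $u\in L^\times$ satisfy $w(u)\notin\Gamma_\La\otimes\Q$. Then all root towers of $u$ over the henselization $L_w$ are good.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\La$ is countable, the points in (1) form a countable set. The points of type $3$ are covered by countably many segments $I$ with ends of type $2$, on each of which $|h|$ is strictly monotone for some $h\in\La[t]$. Indeed, one can take segments on the rays joining algebraic points to $\infty$. By Corollary \ref{cor:remove} and Lemma \ref{lem:point}, it suffices to show that the set of points of type $3$ of such an $I$ is removable.

Let $\varphi_L(u)\ne0$, and let $G\subset X_L$ be the finite graph over $I$. Multiplying $u$ by a large power of $h^\ell$, we may assume that $\log|u|$ has non-zero slope everywhere on $G$. Then (3) applies to every point of type $3$ of $G$ and to every branch along $G$. For each such $w$, all factors of $L_w[u;n]$ are good for some $n$.

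This goodness is witnessed by finitely many good covers. Consider the decomposition groups in a Galois cover which contains them and splits $L[u;n]$. Their constancy along edges shows that all factors of $L_x[u;n]$ are good for $x$ in an open interval containing $w$, or adjacent to $w$ if $w$ is a branch. By compactness of $G$, a single $n$ works for all points of type $3$ of $G$. Some factor $L'$ of $L[u;n]$ has $\varphi_{L'}\ne0$, as required.
\end{proof}

\section{The class \texorpdfstring{$\CC$}{C}}

\subsection{Divisible value groups and PAC fields}

Let $\CD$ be a class of countable $\ell$-special fields of characteristic different from $\ell$, stable under algebraic extensions. Let $\CD^\natural$ be the class of countable $\ell$-special fields having an equicharacteristic henselian valuation of finite rank, possibly trivial, with divisible value group and residue field in $\CD$. It is stable under algebraic extensions, and $(\CD^\natural)^\natural=\CD^\natural$.

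\begin{lem}\label{lem:closed}
Let $K$ be a function field in one variable over $\La\in\CD^\natural$, and let $\CS$ be a splitting class over $K$ containing $\CD^\natural$. Let $M$ be a finite extension of the henselization of $K$ at a closed point. Then $\CS$ is non-empty and $N_1(\CS_M)=M^\times/\ell$.
\end{lem}
\begin{proof}
The uniformizers generate $M^\times$. The $\ell$-closure of a root tower of a uniformizer has value group $\Q$ and residue field algebraic over $\La$. So it lies in $\CD^\natural$.
\end{proof}

\begin{prop}\label{prop:natural}
If all fields in $\CD$ are $\CD^\natural$-normic, then so are all fields in $\CD^\natural$.
\end{prop}
\begin{proof}
By induction on the rank, it suffices to treat a field $\La$ with an equicharacteristic henselian real valuation, such that $\Gamma_\La$ is divisible and $\kappa_\La\in\CD^\natural$ is $\CD^\natural$-normic. Let $\CS$ be a splitting class over $K=\La(t)$ containing $\CD^\natural$. We check the assumptions of Proposition \ref{prop:criterion}.

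The $\ell$-closures of the fields in (2) and (3) have divisible value group of finite rank and residue field algebraic over $\kappa_\La$. So they are good. Algebraic points are norm points by Lemma \ref{lem:closed}. Let $M/K_x$ be finite, with $x$ of type $2$. Then $\Gamma_M=\Gamma_\La$ and $\trdeg(\kappa_M/\kappa_\La)=1$, and the residual class of $\CS_M$ contains $\CD^\natural$. We conclude by Lemma \ref{lem:formal}(1) and \eqref{eq:res}.
\end{proof}

Suppose $\ell\ne p$ until the end of this subsection. Let $\CP$ be the class of countable $\ell$-special PAC fields of characteristic $p$, and put $\CT=\CP^\natural$. The fields in $\CT$ are Euler fields by Lemma \ref{lem:euler}. Let $\CT_1$ be the class of countable $\ell$-special fields of transcendence degree at most $1$ over a subfield in $\CT$.

\begin{prop}\label{prop:PAC}
All fields in $\CT$ are $\CT$-normic, and all fields in $\CT_1$ are $\CT_1$-normic.
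\end{prop}
\begin{proof}
The second assertion follows from the first. Indeed, let $\La$ have transcendence degree at most $1$ over $E\in\CT$. If a class $\CS$ over $\La(t)$ contains $\CT_1$, then $\CS^{E(t)}$ contains $\CT$.

By Proposition \ref{prop:natural}, it remains to prove $N_1(\CS)=K^\times/\ell$ when $K$ is a function field in one variable over a field in $\CP$ and $\CS$ contains $\CT$. There is a good finite Galois extension of $K$. It is reached by an extension of degree prime to $\ell$, followed by cyclic extensions of degree $\ell$. Hence it suffices to prove, for every such $K$ and every cyclic extension $K'/K$ of degree $\ell$, that $K^\times/\ell$ is generated by $N_1(\CS)$ and the norms from $K'$. Equivalently, every $\xi\in\Br(K'/K)$ should be a sum of corestrictions of classes split by $K'$ over good extensions. Let $\psi\in H^1(K,\Z/\ell)$ define $K'$.

For $L/K$ finite, with field of constants $E_L$, there is an exact sequence
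\begin{equation}\label{eq:brauer}
0\to\Br L\to\bigoplus_y\Br L_y\xrightarrow{\ \sigma_L\ }H^1(E_L,\Q/\Z)
\end{equation}
(compare \cite{Efr}). Here $y$ runs through the closed points, the residue map identifies $\Br L_y$ with $H^1(\kappa(y),\Q/\Z)$, and $\sigma_L$ is the sum of the corestrictions. The sequence follows from Tsen's theorem and the Galois cohomology of the divisor sequence, because $\mathrm{cd}\,E_L\le1$ and torsors under the Jacobian are trivial. It is compatible with corestriction.

Apply Lemma \ref{lem:closed} at the points where $\xi$ is locally non-zero. We obtain finitely many good finite separable extensions $L_j$, $j\ge1$, and local classes $\eta_j=(\psi,a_j)\in\Br(L_{j,y_j})$, whose corestrictions add up to the image of $\xi$ in $\bigoplus_z\Br K_z$. Let $M/K$ be a finite Galois extension containing $K'$ and the $L_j$.

There is a good finite separable extension $L_0/K$ linearly disjoint from $M\ol{E_K}$. To see this, let $K_1/K$ be finite separable with this disjointness property. Let $P\in K_1[x,y]$ be absolutely irreducible and separable in $y$. Since $E_K$ is infinite, there is $a\in K_1$ such that $P(a,y)$ is separable and irreducible over $K_1M\ol{E_K}$, by Hilbert's irreducibility theorem \cite[Corollary 12.2.3 and Proposition 13.2.1]{FJ}. Adjoining a root preserves the disjointness. After countably many such steps we reach a field over which every geometrically integral plane curve has a point, that is, a PAC field \cite[Theorem 11.2.3]{FJ}. It is good, so it contains a suitable $L_0$.

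Put $E_j=E_{L_j}$ and $\delta_j=\sigma_{L_j}(\eta_j)\in H^1(E_j,\Z/\ell)$. The field $L_jL_0$ has constant field $E_j$. We claim that it carries a local class $\eta'_j$, split by $K'$, with $\sigma_{L_jL_0}(\eta_j')=\delta_j$.
\begin{itemize}
\item If $\psi|_{L_j}$ comes from $E_j$, then $\delta_j$ is a multiple of it. Take the corresponding multiple of $(\psi,\pi)$, where $\pi$ is a uniformizer at any $E_j$-point.
\item Otherwise $\psi-\delta_j$ defines a geometrically integral cover of the curve of $L_jL_0$. As $E_j$ is PAC, there is an $E_j$-point of that curve where $\psi$ is unramified and specializes to $\delta_j$. Take $(\psi,\pi)$ at this point.
\end{itemize}
By \eqref{eq:brauer}, each $\eta_j-\cores_{L_jL_0/L_j}\eta'_j$ comes from $\Br L_j$. Likewise $\sum_j\cores_{L_jL_0/L_0}\eta_j'$ comes from $\Br L_0$, because $E_{L_0}=E_K$ and its image under $\sigma_{L_0}$ is $\sigma_K(\xi)=0$. These global classes are locally split by $K'$, hence split by $K'$ by the injectivity in \eqref{eq:brauer}. Their corestrictions add up to $\xi$.
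\end{proof}

\subsection{Fields of mixed characteristic}

Let $\La$ be a countable $\ell$-special field of characteristic $0$, henselian for a real valuation $v$ with $v(p)=1$. The elements of $\La^\times$ having a compatible system of $\ell$-power roots form a divisible group. Their valuations form a $\Q$-vector space $\Delta_\La\subset\Gamma_\La$. Let $\La^\sharp\subset\wh\La$ be the closed subfield generated by the elements having a compatible system of $p$-power roots in $\wh\La$.

\begin{df}
The class $\CW$ consists of the fields $\La$ as above which satisfy the following condition.
\begin{itemize}
\item If $\ell\ne p$: there is a subfield $E\subset\kappa_\La$ lying in $\CT$ such that
\begin{equation}\label{eq:dim}
\trdeg(\kappa_\La/E)+\dim_\Q\big((\Gamma_\La\otimes\Q)/\Delta_\La\big)\le1 .
\end{equation}
\item If $\ell=p$: the field $\La$ lies in the completion of the algebraic closure of $\La^\sharp$.
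\end{itemize}
We put $\CC=\CW^\natural$.
\end{df}

The class $\CW$ is stable under algebraic extensions. It contains the $\ell$-closure of every countable henselian subfield of a $p$-adic field. For $\ell\ne p$, this is because infinite algebraic extensions of $\F_p$ are PAC by the Lang--Weil estimates.

\begin{thm}\label{thm:normic}
All fields in $\CC$ are $\CC$-normic.
\end{thm}
\begin{proof}
By Proposition \ref{prop:natural}, it suffices to treat $\La\in\CW$. Let $\CS$ be a splitting class over $K=\La(t)$ containing $\CC$. The algebraic points of $X_K$ are norm points by Lemma \ref{lem:closed}.

\smallskip
\emph{The case $\ell=p$.} Let $\varphi$ be as in \S\ref{sec:LG}. If $x$ is non-algebraic of type $1$, then $K_x$ embeds in the completed algebraic closure of $\La$, so $x$ is good. The points of types $2$, $3$ and $4$ form the union of the compact sets
\[A_j=\{x: |t(x)|\le j\text{ and $x$ has radius at least }1/j\},\qquad j\ge1.\]
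By Corollary \ref{cor:remove} and Lemma \ref{lem:point}, it suffices to show that each $A_j$ is removable.

Let $\varphi_L(u)\ne0$; we may take $u$ non-constant. Consider the curves attached to the algebras $L[u;n]$. Their points over $A_j$ which are not good form an inverse system of compact sets. A point of the limit would give a field $M$, the union of the corresponding henselizations, which is not good. But $M$ is henselian for a real valuation and algebraic over $\La(u)$, and $-u$ has compatible $p$-power roots in $M$. So the $p$-closure of $M$ lies in $\CW$, a contradiction. Hence one of the compact sets is empty. Some factor $L'$ of the corresponding $L[u;n]$ has $\varphi_{L'}\ne0$.

\smallskip
\emph{The case $\ell\ne p$.} Fix $E$ as in \eqref{eq:dim}. We check the remaining assumptions of Proposition \ref{prop:criterion}.

At a non-algebraic point of type $1$ or a point of type $4$, the residue extension is algebraic and $\Gamma\otimes\Q$ is unchanged. So \eqref{eq:dim} persists and the point is good.

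Let $M/K_x$ be finite, with $x$ of type $2$. Suppose first that $\Delta_\La\neq\Gamma_\La\otimes\Q$, so that $\kappa_\La/E$ is algebraic. The elements $u$ with $v(u)\notin\Delta_\La$ generate $M^\times$. For the $\ell$-closure of a root tower of such a $u$, the two terms in \eqref{eq:dim} are $1$ and $0$. So $u\in N_1(\CS_M)$. Suppose now that $\Delta_\La=\Gamma_\La\otimes\Q$. Then $\Gamma_M$ is divisible, $\kappa_\La\in\CT_1$, and the residual class of $\CS_M$ contains $\CT_1$. Proposition \ref{prop:PAC}, Lemma \ref{lem:formal}(1) and \eqref{eq:res} give $N_1(\CS_M)=M^\times/\ell$. So $x$ is a norm point.

Finally, let $w$ and $u$ be as in Proposition \ref{prop:criterion}(3), and let $M$ be the $\ell$-closure of a root tower of $u$ over $L_w$. We show that $M\in\CW$.

If $w$ is of type $3$, the residue extension is algebraic, and $\Gamma_M\otimes\Q$ is spanned by $\Gamma_\La$ and $w(u)\in\Delta_M$. So \eqref{eq:dim} persists.

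If $w$ is a branch at $y$, we equip $M$ with the real valuation $v$ extending $y$. When $v(u)\notin\Delta_\La$, the two terms in \eqref{eq:dim} are $1$ and $0$ as above. When $v(u)\in\Delta_\La$, choose $\theta\in\La^\times$ with compatible $\ell$-power roots and $v(\theta)=v(u)$. The branch induces a henselian valuation on $\kappa_M$, trivial on $\kappa_\La$. The residue $s$ of $-u/\theta$ has non-zero value for it, and has compatible $\ell$-power roots in $\kappa_M$. Hence the algebraic closure $E'$ of $E(s)$ in $\kappa_M$ is henselian, with value group $\Q$ and residue field algebraic over $E$. Thus $E'\in\CT$. Since $\trdeg(\kappa_M/E')=\trdeg(\kappa_\La/E)$, the pair $(M,E')$ satisfies \eqref{eq:dim}.
\end{proof}

\section{The conjecture of Kato and Kuzumaki}

\begin{thm}\label{thm:main}
Let $k$ be a finite extension of $\Q_p$ and let $K/k$ be finitely generated of transcendence degree $m$. Then $K$ is $C_i^q$ if and only if $i+q\ge m+2$.
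\end{thm}

We first establish two diophantine properties of the fields in $\CC$. Combined with Theorem \ref{thm:normic}, they give the sufficiency. Pfister quadrics give the necessity.

\bigskip
\noindent\textbf{Step 1: zeros of forms over the fields in $\CC$}.

\medskip
We begin with a description of $\CW$ for $\ell=p$.

\begin{lem}\label{lem:tilt}
Suppose $\ell=p$ and $\La\in\CW$. Put $R=\varprojlim_{x\mapsto x^p}\CO_{\wh\La}/p$. Then $R$ is a henselian valuation ring whose fraction field is an Euler field. The image of Fontaine's map $W(R)\to\CO_{\wh\La}$ generates a dense subfield of $\La^\sharp$, and the algebraic closure $\La'$ of this subfield in $\wh\La$ is dense in $\wh\La$.
\end{lem}
\begin{proof}
As usual, $R$ is identified with the set of compatible systems of $p$-power roots in $\CO_{\wh\La}$, and we write $a^\sharp$ for the first term of $a$. It is a complete perfect valuation ring, and Fontaine's map sends $[a]$ to $a^\sharp$. So its image generates a dense subfield of $\La^\sharp$. The density of $\La'$ follows from the definition of $\CW$, the Ax--Sen--Tate theorem and Krasner's lemma.

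By Lemma \ref{lem:euler}(2), it remains to find a root in $R$ of any monic $P\in R[T]$ of degree $n$ prime to $p$. Let $\rho_1,\dots,\rho_n$ be its roots in the tilt of the completed algebraic closure of $\La$. Let $P_j\in\CO_{\wh\La}[T]$ be obtained by replacing each coefficient $a$ of $P$ by $(a^{1/p^j})^\sharp$. Then
\[P_j\equiv\prod_i\big(T-(\rho_i^{1/p^j})^\sharp\big)\pmod p .\]
Since $\wh\La$ is $p$-special, $P_j$ has a root $b_j\in\CO_{\wh\La}$. For some $i$ and infinitely many $j$, we have $b_j\equiv(\rho_i^{1/p^j})^\sharp$ modulo $p^{1/n}$. Along these $j$, for each $r$, the sequence $b_j^{p^{j-r}}$ converges to $(\rho_i^{1/p^r})^\sharp$. Hence $\rho_i\in R$.
\end{proof}

\begin{prop}\label{prop:C2}
Every field in $\CC$ is $C_2$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:ultra}, it suffices to show that $\wh\La$ is $C_2$ for $\La\in\CW$.

Suppose $\ell=p$. The field $\La^\sharp$ is $C_2$ by Lemma \ref{lem:tilt} and Theorem \ref{thm:wittC2}. So is its algebraic closure in $\wh\La$, which is dense. We conclude by Lemma \ref{lem:ultra}(2).

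Suppose $\ell\ne p$. Every element of $\wh\La$ is a $p$-th power, so $\wh\La$ is perfectoid. Its tilt $\wh\La^\flat$ has the same value group, residue field and absolute Galois group \cite[\S3]{Sch}. Embed $E$ in $\wh\La^\flat$ by means of a coefficient field. Choose a homomorphism $\Delta_\La\to\La^\times$ which is a section of $v$. As $\Delta_\La$ is a $\Q$-vector space, it lifts to the tilt.

Let $F$ be the algebraic closure in $\wh\La^\flat$ of the field generated by $E$ and the image of $\Delta_\La$. It is henselian and $\ell$-special, with value group $\Delta_\La$ and residue field algebraic over $E$. So it is an Euler field. Let $\La_1$ be the algebraic closure in $\wh\La$ of the closed subfield generated by the image of $W(\CO_F)$. It is $C_2$ by Theorem \ref{thm:wittC2}. Moreover $E\subset\kappa_{\La_1}$ and $\Delta_\La\subset\Gamma_{\La_1}$.

If $\kappa_\La/\kappa_{\La_1}$ is algebraic and $\Gamma_\La/\Gamma_{\La_1}$ is torsion, then $\wh\La$ is $C_2$ by (K2). Otherwise \eqref{eq:dim} shows that $\kappa_{\La_1}/E$ is algebraic and $\Gamma_{\La_1}=\Delta_\La$. Then $\La_1$ is an Euler field, hence $C_1$. By \eqref{eq:dim} again, there is $y\in\wh\La$ such that (K2) applies to the algebraic closure of $\La_1(y)$ in $\wh\La$. This field is $C_2$ by Lang--Nagata.
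\end{proof}

\medskip
\noindent\textbf{Step 2: norms over the fields in $\CC$}.

\begin{prop}\label{prop:C11}
Let $\La\in\CC$, and let $\CS$ be a splitting class over $\La$ in which all Euler fields algebraic over $\La$ are good. Then $N_1(\CS)=\La^\times/\ell$. In particular $\La$ is $C_1^1$.
\end{prop}
\begin{proof}
By \eqref{eq:res} and Lemma \ref{lem:euler}(3), we may assume $\La\in\CW$.

\smallskip
\emph{The case $\ell\ne p$.} If $\Delta_\La\ne\Gamma_\La\otimes\Q$, the elements $u$ with $v(u)\notin\Delta_\La$ generate $\La^\times$. Their root towers have divisible value group and residue field algebraic over $E$, so they are Euler fields. If $\Delta_\La=\Gamma_\La\otimes\Q$, the residual class $\ol\CS$ contains $\CT$. Either $\kappa_\La\in\CT$, or $\kappa_\La$ has transcendence degree $1$ over $E$. We conclude by Proposition \ref{prop:PAC}, Lemma \ref{lem:formal}(1) and \eqref{eq:res}.

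\smallskip
\emph{The case $\ell=p$.} If $\La^\times/p$ has order at most $p$, the absolute Galois group of $\La$ is procyclic. It is torsion-free because $\La$ is not real. So all norm maps are surjective and we are done. Otherwise $\La^\times/p$ is generated by the elements outside $\pm\La^{\times p}$.

The field $\La'$ of Lemma \ref{lem:tilt} and the field $\La$ are both henselian and dense in $\wh\La$. Their algebraic extensions therefore correspond, with the same completions and the same groups of $p$-th power classes. Let $u\in\CO_{\La'}$ be non-zero and outside $\pm\La'^{\times p}$. The polynomials $T^{p^n}+u$ are irreducible, so all root towers of $u$ over $\La'$ are conjugate. The same is true for $p^pu$. By Lemma \ref{lem:euler}(4), it suffices to show that the root tower of $u$ or that of $p^pu$ has perfectoid completion.

Let $\ol\CO$ be the valuation ring of $\ol{\La'}$. By \cite[Proposition 6.6.6]{GR}, an algebraic extension $M/\La'$ has perfectoid completion if $\Omega_{\ol\CO/\CO_M}=0$. Put $\Omega=\Omega_{\ol\CO/\CO_{\La'}}$. This is a $p$-divisible module in which every element is killed by a power of $p$.

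Choose compatible roots $p_n=p^{1/p^n}$ and put $A=W(R)\otimes_{\Z_p}\Z_p[p_1,p_2,\dots]$. The rings $A$ and $\ol\CO$ have no $p$-torsion, and their $p$-adic completions are perfectoid. Hence $\LL_{\ol\CO/A}\otimes^{\mathbf L}_\Z\F_p=0$ by \cite[Lemma 3.14]{BMS}, and $p$ acts bijectively on $\Omega_{\ol\CO/A}$. This module also vanishes after inverting $p$, because $\ol{\La'}$ is algebraic over the fraction field of the image of $A$. So it is zero.

It follows that $\Omega$ is the increasing union of the cyclic modules $\ol\CO\,dp_n$. Its submodules are thus totally ordered, and every proper submodule is killed by a power of $p$. Since $\Omega$ is $p$-divisible, $\Omega$ is the only submodule containing $u\Omega$.

Let $(u_n)$ be a compatible system of roots of $-u$. Then the $w_n=p_{n-1}u_n$ form a compatible system of roots of $-p^pu$. Let $\Omega_u$ and $\Omega_w$ be the submodules generated by the $du_n$ and by the $dw_n$. The relation
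\[u_n\,dp_{n-1}=dw_n-p_{n-1}\,du_n\]
gives $u\Omega\subset\Omega_u+\Omega_w$. So $\Omega_u=\Omega$ or $\Omega_w=\Omega$. The corresponding root tower $M$ satisfies $\Omega_{\ol\CO/\CO_M}=0$.
\end{proof}

\medskip
\noindent\textbf{Step 3: the property $C_i^q$ for $i+q\ge m+2$}.

\medskip
Finite extensions of $K$ satisfy the same hypotheses as $K$. So it suffices to consider a hypersurface $Z\subset\PP^n_K$ of degree $d$ with $d^i\le n$. The group $\KM_q(K)/N_q(Z/K)$ is killed by the degree of any closed point of $Z$. It is therefore enough to show, for every prime $\ell$ and every symbol $\alpha=\{u_1,\dots,u_q\}$, that
\[\alpha\in N_q(Z/K)+\ell\KM_q(K).\]

Write $K=k(X)$. Choose a countable subfield $k_0$, algebraically closed in $k$, over which $X$, $Z$ and the $u_j$ are defined. Then $k_0$ is henselian and has the same absolute Galois group as $k$. By the base change formula for norms, we may replace $K$ by $k_0(X)$.

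Let $\CS$ be the class of algebraic extensions of $K$ over which $Z$ has a zero-cycle of degree prime to $\ell$. Then $N_q(\CS)$ is the image of $N_q(Z/K)$ in $\KM_q(K)/\ell$. Put $F=k_0(u_1,\dots,u_q)$ and $r=\trdeg(F/k_0)$. It suffices to show that $\alpha\in N_q(\CS^F)$.

For $L/F$ algebraic, the residue fields of $K\otimes_FL$ have transcendence degree $m-r$ over $L$. Since $i\ge m+2-q$, the theorem of Lang and Nagata shows that $L\in\CS^F$ whenever $r\ge q-2$ and $L$ is $C_{r+2-q}$. There are four cases.

\begin{itemize}
\item $r=q$. By Proposition \ref{prop:C2}, $\CS^F$ contains $\CC$. Theorem \ref{thm:normic} and Lemma \ref{lem:formal}(2) give $\alpha\in N_q(\CS^F)$.
\item $r=q-1$. After reordering, $u_1,\dots,u_{q-1}$ is a transcendence basis of $F/k_0$. Euler fields are $C_1$, so those algebraic over $F$ lie in $\CS^F$. By Proposition \ref{prop:C11}, $\CS^F[u_q]$ contains $\CC$. Theorem \ref{thm:normic} and Lemma \ref{lem:formal}(2) give $\{u_1,\dots,u_{q-1}\}\in N_{q-1}(\CS^F[u_q])$. Hence $\alpha\in N_q(\CS^F)$.
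\item $r=q-2$. Then $\ol F\in\CS^F$, so some finite extension $L/F$ lies in $\CS^F$. Since $\mathrm{cd}\,F\le q$, the corestriction $H^q(L,\mu_\ell^{\otimes q})\to H^q(F,\mu_\ell^{\otimes q})$ is surjective. We conclude by the norm residue isomorphism $\KM_q/\ell\simeq H^q(-,\mu_\ell^{\otimes q})$ of Rost and Voevodsky \cite{Voe}.
\item $r<q-2$. Then $\mathrm{cd}\,F<q$, so $\KM_q(F)/\ell=0$ by the same theorem.
\end{itemize}

\medskip
\noindent\textbf{Step 4: failure of $C_i^q$ for $i+q\le m+1$}.

\medskip
After a finite extension, we may assume that $K$ is the function field of a $k$-variety with a smooth rational point. Let $t_1,\dots,t_m$ be local parameters at this point, and let $(a,b)$ be the quaternion division algebra over $k$. Put $(c_1,\dots,c_{m+2})=(a,b,t_1,\dots,t_m)$. Successive residues show that the cup product of the $(c_j)$ is non-zero in $H^{m+2}(K,\Z/2)$.

Let $Z\subset\PP^n_K$ be the quadric of the Pfister form $\langle\!\langle c_1,\dots,c_{i+1}\rangle\!\rangle$. Here $n=2^{i+1}-1\ge2^i$. The class $\gamma=(c_1)\cup\dots\cup(c_{i+1})$ vanishes over every field over which $Z$ has a point. By the projection formula, cup product with $\gamma$ kills $N_q(Z/K)$. It does not kill $\{c_{i+2},\dots,c_{i+q+1}\}$. So $K$ is not $C_i^q$. This completes the proof of Theorem \ref{thm:main}. \qed

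\begin{thebibliography}{99}

\bibitem{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem{Ber93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu 3 (2004).

\bibitem{Duc} A. Ducros, \emph{La structure des courbes analytiques}, book manuscript.

\bibitem{Efr} I. Efrat, \emph{A Hasse principle for function fields over PAC fields}, Israel J. Math. 122 (2001).

\bibitem{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. 24 (2015).

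\bibitem{FJ} M. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{Gam} F. Gambardella, \emph{Kato--Kuzumaki's properties for function fields over higher local fields}, arXiv:2504.13100.

\bibitem{GK} F. Gambardella and K. Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.

\bibitem{HHK} D. Harbater, J. Hartmann and D. Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).

\bibitem{Ill} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki}, Algebra Number Theory 12 (2018).

\bibitem{ILA} D. Izquierdo and G. Lucchini Arteche, \emph{On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves}, Algebra Number Theory 18 (2024).

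\bibitem{JK} F. Jahnke and K. Kartas, \emph{Beyond the Fontaine--Wintenberger theorem}, J. Amer. Math. Soc. 38 (2025).

\bibitem{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory 24 (1986).

\bibitem{KS} K. Kato and S. Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).

\bibitem{Kuh} F.-V. Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. reine angew. Math. 719 (2016).

\bibitem{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).

\bibitem{Meh} V. Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. 155 (2019).

\bibitem{Mer} A. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem{MB} L. Moret-Bailly, \emph{An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. 139 (2012).

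\bibitem{Nag} M. Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A 30 (1957).

\bibitem{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem{Voe} V. Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{Wit} O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. 164 (2015).

\end{thebibliography}
\end{document}
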